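# Negatively Curved Manifolds with No Negatively Curved Einstein Metric on Any Finite Cover

Claude

*Autonomous unpublished manuscript*

Hamilton [H] introduced the Ricci flow as a way of producing Einstein metrics, and Ye [Y] showed that an Einstein metric of negative sectional curvature attracts all nearby metrics. Ye's work was guided by the hope that every metric with curvature sufficiently close to $-1$ could be uniformized in this way. One cannot ask for a hyperbolic limit, because of the branched covers of Gromov and Thurston [GT]. But many of these covers do carry negatively curved Einstein metrics, by Fine–Premoselli [FP] and Hamenstädt–Jäckel [HJ]. Guenancia–Hamenstädt [GH] found Kähler analogues.

Farrell and Ontaneda [FO] showed that, above dimension 10, the flow can fail to converge to a negatively curved Einstein metric, however good the pinching. Their bad metrics live on hyperbolic manifolds and come from an exotic smooth structure that disappears in a finite cover. So it remained conceivable that every closed negatively curved manifold has a negatively curved Einstein metric, once we allow a better initial metric, a finite cover, or a different smooth structure.

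The purpose of this note is to show that in every dimension $n\ge 4$ there are examples for which no initial metric and no finite cover will do. For $n\geq 5$ the obstruction lies in the fundamental group. All manifolds are connected, and "curved" refers to sectional curvature.

*Definition.* An *Einstein model* for a closed manifold $M$ is a closed negatively curved Einstein manifold that is homotopy equivalent to a finite cover of $M$.

**Theorem 1.** *Given $\epsilon>0$, there is a closed Kähler surface $M^4$, with sectional curvatures in $[-4-\epsilon,-\frac17+\epsilon]$, such that no finite cover of $M$ admits a nonpositively curved Einstein metric, Kähler or not.*

**Theorem 2.** *Given $n\geq5$ and $\epsilon>0$, there is a closed Riemannian $n$-manifold, with sectional curvatures in $[-1-\epsilon,-1]$, that has no Einstein model.*

Both proofs use the following comparison principle.

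**Proposition.** *Let $f_0:(M,g)\to(N,h)$ be a homotopy equivalence of closed orientable $n$-manifolds, $n\ge4$. Assume that $h$ is nonpositively curved and $Ric_h=-(n-1)h$.*

*(a) If $scal_g\geq-n(n-1)$, then $vol(M)\geq vol(N)$.*

*(b) If $Ric_g=-(n-1)g$ and both metrics are negatively curved, then $f_0$ is homotopic to an isometry.*

For hyperbolic $h$, part (a) is the inequality conjectured by Schoen [Sc]. It was proved under a Ricci bound by Besson, Courtois and Gallot [BCG]. For Kähler–Einstein surfaces the corresponding inequality is LeBrun's [L1], [L2]. Here the Proposition is a tool. As I know of no published proof, a complete one is given after the proofs of the two theorems.

**Proof of Theorem 1.** We divide a ball quotient by a complex reflection of order 3 and smooth the resulting cone angle. Smoothings of this kind go back to [MS] and [GT].

**Claim 1.** *For every $R$ there is a closed complex hyperbolic surface $X$ with a holomorphic isometry of order 3 whose fixed set is a nonempty union $D$ of totally geodesic complex curves, with an embedded tubular neighborhood of radius $R$.*

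Let $\mathbb F=\mathbb Q(\sqrt2)$, $\zeta=e^{2\pi i/3}$ and $\mathbb E=\mathbb F(\zeta)$. The Hermitian form $-(1+\sqrt2)|z_0|^2+|z_1|^2+|z_2|^2$ is unimodular over $\mathcal O_{\mathbb E}$ and is definite at the second real place of $\mathbb F$. Hence its integral unitary group is a cocompact lattice $\Gamma\subset U(2,1)$. It contains $\rho=\mathrm{diag}(1,1,\zeta)$.

Let $\ell$ be a large multiple of 27. Then every nontrivial element of the principal congruence subgroup $\Gamma(\ell)$ moves every point of $\mathbb CH^2$ by more than $4R$. Put $X=\mathbb CH^2/\Gamma(\ell)$, with the isometry induced by $\rho$.

Suppose $s\in\Gamma(\ell)\rho$ has a fixed point. Then $s^3=1$. Since $\mathrm{tr}\,s\equiv2+\zeta$ modulo $\ell$, and $\ell$ is large, the eigenvalues of $s$ are $1,1,\zeta$. The orthogonal projection $p=(s-1)/(\zeta-1)$ onto the $\zeta$-eigenline is integral and congruent to $\mathrm{diag}(0,0,1)$ modulo 9.

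Let $t\in\mathbb F$ be the Hermitian square of the vector $p(0,0,1)$. It is a local norm from $\mathbb E$ at the following places:

- at 3, the only ramified prime, because $t\equiv1$ modulo 9;
- at every other finite prime, because the image of $p$ is an orthogonal summand of a unimodular lattice;
- at the second real place, by definiteness.

By Hilbert reciprocity, $t>0$ at the first real place too. So the fixed set of $s$ is a complex line.

If the fixed lines of $s,s'\in\Gamma(\ell)\rho$ are within $2R$ of each other, then $s^{-1}s'\in\Gamma(\ell)$ moves some point by at most $4R$, and $s=s'$. This proves the claim.

Normalize $X$ to have holomorphic curvature $-4$. Let $r$ be the distance to $D$ and put $x=\cosh^2r$. On the tube the metric is
$$\frac{dx^2}{4\Theta(x)}+\Theta(x)\,\theta^2+x\,g_D,\qquad \Theta(x)=x^2-x,$$
where $\theta$ is the connection form of the normal circle bundle and $d\theta=2\,dA_D$. Every positive function $\Theta$ gives a Kähler metric, by Calabi's ansatz. By symmetry, its curvature is determined by the holomorphic curvatures $H_1,H_2$ of the normal and horizontal complex lines and their bisectional curvature $B$. These are
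$$H_1=-2\Theta'',\qquad H_2=-\frac4x-\frac{4\Theta}{x^2},\qquad B=-2\Big(\frac{\Theta}{x}\Big)'.$$
The curvature operator is negative definite on $(1,1)$-forms exactly when $H_1<0$, $B<0$ and $H_1H_2>B^2$.

On $M=X/\mathbb Z_3$ the normal angle has period $2\pi/3$. Let $c:\mathbb R\to[1,3]$ be smooth, equal to 3 on $(-\infty,1]$ and to 1 on $[2,\infty)$. Take $T$ large and $\cosh^2R>3T$. Replace the metric on the tube in $M$ by the one given by
$$\Theta(x)=x^2-c(x/T)\,x,\qquad x\geq3.$$
Since $\Theta(3)=0$ and $\Theta'(3)=3$, it closes up smoothly along $x=3$. So $M$ is a closed Kähler surface.

For $x\geq T$ the curvature is within $O(1/T)$ of that of $\mathbb CH^2$. For $3\leq x\leq T$ we have
$$H_1=-4,\qquad B=-2,\qquad H_2=-4+8/x\leq-4/3.$$
Hence the curvature operator is negative definite on $(1,1)$-forms everywhere.

To find the pinching for $x\le T$, let $\alpha,\beta$ be the components of a unit decomposable bivector along the normal and horizontal lines. Then $|\alpha|+|\beta|\leq1$, and the sectional curvature is $-1-3(\alpha+\beta)^2+8\beta^2/x$. This lies in $[-4,-\frac17]$.

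A component $D_0$ of $D$ has self-intersection $\frac12\chi(D_0)$. Its image $\Sigma\subset M$ is therefore a smooth complex curve with
$$\Sigma\cdot\Sigma=\tfrac32\chi(\Sigma)<0.\tag{1}$$
Every finite cover $\hat M$ of $M$ contains a curve satisfying (1).

Suppose $h$ is a nonpositively curved Einstein metric on $\hat M$. It is not flat, so we may assume $Ric_h=-3h$. The canonical bundle of $\hat M$ is ample, so by Aubin and Yau there is a Kähler–Einstein metric $g$ with $Ric_g=-3g$. By part (a) of the Proposition,
$$\int scal_h^2\,dvol_h\ \leq\ \int scal_g^2\,dvol_g=32\pi^2c_1^2(\hat M).$$
LeBrun's Seiberg–Witten estimate [L1], [L2] says that every metric on a minimal surface of general type has $\int scal^2\geq32\pi^2c_1^2$. Equality holds only if the metric is Kähler–Einstein for some complex structure compatible with the orientation. Thus $h$ is Kähler.

Siu's theorem [Si] says that a compact Kähler manifold homotopy equivalent to one of strongly negative curvature and complex dimension at least 2 is biholomorphic or conjugate biholomorphic to it. It applies to $\hat M$, by the definiteness proved above. Hence the Kähler surface $(\hat M,h)$ also contains a smooth complex curve $\Sigma$ satisfying (1). By adjunction $K\cdot\Sigma=\frac52|\chi(\Sigma)|$, so
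$$area_h(\Sigma)=\tfrac{2\pi}{3}K\cdot\Sigma=\tfrac{5\pi}{3}|\chi(\Sigma)|.$$

Write a tangent plane as $(\xi^++\xi^-)/\sqrt2$ with unit $\xi^\pm\in\Lambda^\pm$. Its $h$-curvature is
$$-1+\tfrac12\langle\mathcal W^+\xi^+,\xi^+\rangle+\tfrac12\langle\mathcal W^-\xi^-,\xi^-\rangle .$$
The self-dual Weyl tensor $\mathcal W^+$ equals $-2$ on the Kähler form and $1$ on its orthogonal complement. Keeping $\xi^-$ fixed and changing $\xi^+$, we see that a complex line of curvature $H$ yields a plane of curvature $H+\frac32$. So $H\leq-\frac32$ for every complex line. The Gauss equation and Gauss–Bonnet now give
$$2\pi|\chi(\Sigma)|\geq\tfrac32\,area_h(\Sigma)=\tfrac{5\pi}2|\chi(\Sigma)|.$$
This contradiction proves Theorem 1.

**Proof of Theorem 2.** We construct a pinched manifold with a finite symmetry group that cannot be made isometric. The idea of detecting a locally knotted subspace from far away comes from Davis, Januszkiewicz and Lafont [DJL]. For related failures of Nielsen realization see [DL], [BW].

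By Giffen [Gi] (see also [Go]), $\mathbb Z_3$ acts smoothly on $S^4$ with fixed set a knotted 2-sphere $k$ whose group $\pi_1(S^4\setminus k)$ is nonabelian. Let $G=\mathbb Z_3\times\mathbb Z_2$ act on the join $S^{n-1}=S^4*S^{n-6}$, with $\mathbb Z_2$ acting antipodally on the second factor. This factor is empty if $n=5$.

Choose an invariant PL triangulation. By [AI], some iterated barycentric subdivision $\mathcal T$ of it is the boundary complex of a convex polytope. The complex $\mathcal T$ is flag, and its vertex set $I$ has an invariant coloring by $n$ colors, distinct on each simplex. Consider the Davis cube complex
$$\mathcal K=\bigcup_{\Delta\in\mathcal T}[-1,1]^\Delta\times\{\pm1\}^{I\setminus\Delta},$$
on which $G$ acts by permuting coordinates. We have the following.

(I) Every vertex link of $\mathcal K$ is $\mathcal T$. So $\mathcal K$ is a nonpositively curved closed $n$-manifold.

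(II) $\mathcal K$ is a smooth cubulation. Indeed, $\mathcal T$ underlies a complete simplicial fan. So $\mathcal K$ is identified with the quotient of a complement of coordinate subspaces in $\mathbb R^I$ by a free, proper, diagonal action of $\mathbb R^{|I|-n}$ (take real points in [BP, §6.5]). Each top-dimensional cube is the standard cube in a chart $\mathbb R^\Delta$ of this quotient.

(III) Multiplying the coordinates of each color gives a $G$-invariant map $\mathcal K\to[-1,1]^n$, which is an isomorphism on each top-dimensional cube.

The Charney–Davis hyperbolization [CD] of $\mathcal K$ is the fiber product, over $[-1,1]^n$, of $\mathcal K$ with a hyperbolizing piece. It is locally CAT$(-1)$, it has the same links as $\mathcal K$, and $G$ acts on it isometrically through the first factor. Let $M$ be a component containing a vertex over $(1,\dots,1)$. This vertex is fixed by $G$.

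Ontaneda's theorem [O] says that, for a suitable piece, the hyperbolization of a smooth cubulation is homeomorphic to a Riemannian manifold with curvatures in $[-1-\epsilon,-1]$. We use such a piece. It remains to show that $M$ has no Einstein model.

Let $\tilde M$ carry the CAT$(-1)$ metric, and lift $G$ so that it fixes a vertex $y_0$. Then $\Lambda=\pi_1M\rtimes G$ acts properly and cocompactly on $\tilde M$. Let $Y$ and $Z$ be the fixed sets of $\mathbb Z_2$ and of $G$. They are convex, and they are PL manifolds of dimensions 5 and 3, with vertex links $S^4$ and $k$. Near $y_0$ the pair $(Y,Z)$ is the cone on $(S^4,k)$. Write $N_r$ for closed $r$-neighborhoods in $Y$.

**Claim 2.** *The group $\pi_1(Y\setminus Z)$ is nonabelian. For every $r>0$, the set $Y\setminus N_r(Z)$ is connected and its fundamental group maps onto $\pi_1(Y\setminus Z)$.*

Let $B$ be a small open ball about $y_0$, and $B'$ the closed ball of half the radius. Let $U$ be an open metric neighborhood of $Z$, so thin that $U\cap(B\setminus B')$ lies in the cone on a tubular neighborhood of $k$.

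Over $B\setminus Z$ take the universal covering, a principal $\pi_1(S^4\setminus k)$-bundle. Over $U\setminus(B'\cup Z)$ take the principal bundle whose monodromy along a loop is the meridian raised to the linking number of the loop with $Z$. These bundles are isomorphic on the overlap, so they glue. Hence the knot group injects into $\pi_1((U\cup B)\setminus Z)$.

Moving points along geodesics towards $Z$ gives a map $Y\setminus Z\to U\setminus Z$ which is the identity near $y_0$. So the knot group injects into $\pi_1(Y\setminus Z)$.

For the second assertion put $\Omega=Y\setminus Z$ and $A=N_r(Z)\setminus Z$. Multiplying the distance to $Z$ by $e^{-t}$ defines a proper map $A\times[0,\infty)\to A$ which is the identity at $t=0$. So $H^*_c(A;\mathcal L)=0$ for every local system $\mathcal L$. By duality in the orientable manifold $\Omega$, we get $H_*(\Omega,\Omega\setminus A;\mathcal L)=0$. Taking $\mathcal L=\mathbb Z[\pi_1\Omega]$, we see that $\Omega\setminus A$ has connected preimage in the universal cover of $\Omega$. This proves the claim.

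Now suppose $N$ is an Einstein model for $M$. Passing to a finite cover, we may assume that $N$ is orientable and that $\pi_1N$ is normal in $\Lambda$. By part (b) of the Proposition, conjugation of $\pi_1N$ by any element of $\Lambda$ is induced by an isometry of $\tilde N$. This isometry is unique, since $\pi_1N$ has trivial centralizer in $Iso(\tilde N)$. So the action of $\pi_1N$ extends to $\Lambda$, and there is a coarsely $\Lambda$-equivariant quasi-isometry $\tilde M\to\tilde N$.

Let $Y'\supset Z'$ be the fixed sets of $\mathbb Z_2$ and $G$ in $\tilde N$. They are nonempty and totally geodesic. In a CAT(0) space, the distance from a point to the fixed set of a finite group is comparable to the diameter of its orbit. We therefore obtain quasi-inverse quasi-isometries $\phi:Y\to Y'$ and $\psi:Y'\to Y$ which match $Z$ and $Z'$ up to bounded distance. We may take them continuous.

Each component of $Y'\setminus N_{r'}(Z')$ has the homotopy type of a sphere or a point, so its fundamental group is abelian. By Claim 2 there are two loops with a common base point, as far from $Z$ as we like, that do not commute in $\pi_1(Y\setminus Z)$. The $\phi$-image of their commutator bounds a disc far from $Z'$. Apply $\psi$, and use the bounded geodesic homotopy from $\psi\phi$ to the identity. The commutator is then trivial in $\pi_1(Y\setminus Z)$. This contradiction proves Theorem 2.

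**Proof of the Proposition.** The plan is to minimize a weighted integral of the sum of the singular values of $df$. The orthogonal part of $df$ is then a frame that is divergence free for the weight, and this gives a pointwise inequality for the scalar curvature. (Special orthonormal frames were used in a similar spirit by Nester [Ne].) The weight is chosen by a fixed point argument, so that the minimizer is Lipschitz.

Take $f_0$ smooth. Unmarked integrals are over $(M,g)$, and $C$ denotes constants depending only on $g,h,f_0$.

For a map $f:M\to N$, let $\lambda_1\geq\dots\geq\lambda_n\ge 0$ be the singular values of $df$, with orthonormal bases such that $df(u_i)=\lambda_iu_i'$. Put
$$\sigma=\sum\lambda_i,\qquad J=\prod\lambda_i,\qquad a_{ij}=-sec_h(u_i',u_j'),\qquad a_{ii}=0.$$
The symmetric matrix $(a_{ij})$ has nonnegative entries and row sums $n-1$. The weighted arithmetic–geometric mean inequality gives
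$$\sum a_{ij}\lambda_i\lambda_j\geq n(n-1)J^{2/n}.\tag{2}$$

Let $U,U'$ be sections of $T^*M\otimes f^*TN$ with $U(u_i)=p_iu_i'$ and $U'(u_i)=q_iu_i'$. Integrating by parts and commuting derivatives gives
$$\int\langle \mathrm{div}\,U,\mathrm{div}\,U'\rangle=\int\Big(\sum\langle\nabla_iU_j,\nabla_jU'_i\rangle+\sum Ric_g(u_i,u_i)\,p_iq_i+\sum a_{ij}\lambda_i\lambda_j\,p_jq_i\Big).\tag{3}$$
By smooth approximation, (3) holds for $f\in C^0\cap W^{2,2}\subset W^{1,4}$ when $U,U'$ are $C^1$ functions of $df$ with bounded derivative, possibly multiplied by a $C^1$ function on $M$.

Let $\kappa$ be large, and put $L=\kappa+1$ and $\delta=\kappa^{-2/3}$. Let $\varepsilon>0$ be small in terms of $\kappa$. Define an even $C^2$ function $\varphi$ by $\varphi(0)=0$ and
$$\varphi'(\lambda)=\begin{cases}\lambda/(4\varepsilon),&0\leq\lambda\leq2\varepsilon,\\ 1-\varepsilon/\lambda,&2\varepsilon\leq\lambda\leq L,\\ 1-\varepsilon/L+\varepsilon(\lambda-L)/L^2,&\lambda\geq L.\end{cases}$$
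Then $\varepsilon/L^2\leq\varphi''\leq1/(4\varepsilon)$. Also $\varphi'(\lambda)/\lambda$ is nonincreasing, so $\lambda\varphi'\leq2\varphi$.

The function $F(df)=\sum\varphi(\lambda_i)$ is $C^2$ and convex, with the same Hessian bounds. Its gradient $S=F'(df)$ is given by $S(u_i)=\varphi'(\lambda_i)u_i'$. For small $\varepsilon$, $F(df)\leq\kappa$ implies $\sigma\leq L$. Constants written $C'$ may depend on $\kappa$, and on the function $\eta$ below, but not on $\varepsilon$.

**Claim 3.** *There are a Lipschitz map $f\in W^{2,2}$ homotopic to $f_0$, and an integrable function $W\geq1$ with $w=\log W\in W^{1,2}$, with the following properties. Put $m=\delta\int(W-1)$ and $v=\delta(1-1/W)$, and let $\bar W$ be the mean of $W$.*

*(i) $\sigma\leq L$, $\ \int\sigma\leq C$, $\ \varepsilon\int|\nabla df|^2\leq C'$, $\ m\leq C/\kappa$, and $\|W-\bar W\|_{L^{n/(n-1)}}\leq C/\kappa$.*

*(ii) $\mathrm{div}\,S=-S(\nabla w)$, and $\Delta w+|\nabla w|^2\leq v$ weakly.*

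*(iii) If $Ric_g\geq-(n-1)g$, then $\int\sum a_{ij}\lambda_i^2\lambda_j+\kappa m\leq(n-1)\int W\sigma+C\delta$.*

First fix a positive weight $W\in C^1$ with bounded Laplacian. We minimize $E(f)=\int WF(df)$ over continuous $W^{1,2}$ maps homotopic to $f_0$.

We have $F(A)=\mathrm{tr}\,\Phi(A^*A)$ with $\Phi(t)=\varphi(\sqrt t)$ concave. Hence
$$F(A')\leq F(A)+\mathrm{tr}\big(\Phi'(A^*A)(A'^*A'-A^*A)\big).$$
Given a smooth $f$, choose a smooth metric on $M$ whose Dirichlet form has coefficients uniformly close to $W\Phi'(df^*df)$. Replace $f$ by the homotopic Eells–Sampson harmonic map for that metric. By the last inequality, $E$ increases by an arbitrarily small amount at most.

So there is a minimizing sequence consisting of harmonic maps, of bounded energy, for uniformly equivalent metrics. Their lifts have bounded oscillation on unit balls, by Moser's estimate for the subharmonic functions $d(\tilde f,y)$. They are then equicontinuous, by the Hölder estimate of [HJW] for harmonic maps into regular balls, which depends on the domain metric only through its ellipticity constants. A subsequence converges to a minimizer $f$, and $\mathrm{div}(WS)=0$.

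A continuous weak solution of a uniformly convex variational problem with natural quadratic growth lies in $W^{2,2}$ [Mo, §1.11]. We may therefore take $U=WS$ and $U'=df$ in (3). This gives
$$\int W\Big(\frac{\varepsilon}{L^2}|\nabla df|^2+\sum a_{ij}\lambda_i^2\lambda_j\varphi'(\lambda_j)\Big)-\int F(df)\,\Delta W\leq-\int W\sum Ric_g(u_i,u_i)\lambda_i\varphi'(\lambda_i).\tag{4}$$

The function $F(df)$ does not depend on the choice of minimizer. Indeed, along the geodesic homotopy between two minimizers, $A=df_t$ satisfies a Jacobi equation $\ddot A=\mathcal RA$ with $\mathcal R\geq0$. Hence
$$\partial_t^2F(A)=F''(\dot A,\dot A)+\mathrm{tr}(\mathcal RAS^*)\geq\varepsilon L^{-2}|\dot A|^2,$$
which forces $\dot A=0$.

Now fix $\tau>0$. Let $\mathcal C$ be the set of solutions $W$ of
$$-\Delta W+\delta(W-1)=\nu,\qquad0\leq\nu\leq1/\tau.$$
It is convex and compact in $C^1$, and its members satisfy $W\geq1$. Map $\mathcal C$ to itself by sending $W$ to the solution with
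$$\nu=\tau^{-1}\min\{(F(df)-\kappa)_+,1\},$$
where $f$ is a minimizer for $W$.

This map is continuous. For if $W_k\to W$, the minimizers constructed above are equicontinuous, and (4) bounds their Hessians in $L^2$. So a subsequence converges to a minimizer for $W$, with differentials converging almost everywhere. By Schauder's theorem there is a fixed point $W_\tau$, with corresponding $f_\tau$ and $\nu_\tau$.

Comparison with $f_0$ gives $\int W_\tau F(df_\tau)\leq C\int W_\tau$. Since $\nu_\tau$ is supported where $F(df_\tau)\geq\kappa$, inequality (4) gives
$$\kappa\int\nu_\tau\leq C\int W_\tau=C\Big(vol(M)+\delta^{-1}\int\nu_\tau\Big).$$
As $\kappa\delta$ is large, we conclude that
$$\int\nu_\tau\leq C/\kappa,\qquad \int W_\tau\leq C,\qquad \|\Delta W_\tau\|_{L^1}\leq C/\kappa.$$
Also, $w_\tau=\log W_\tau$ satisfies $\Delta w_\tau+|\nabla w_\tau|^2\leq\delta(1-1/W_\tau)$, so it is bounded in $W^{1,2}$.

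Let $\tau\to0$ along a subsequence. Then $W_\tau\to W$ in $L^{n/(n-1)}$, and $w_\tau\to w$ weakly in $W^{1,2}$. By the Hessian bound in (4), $f_\tau\to f$ strongly in $W^{1,2}$. The bound on $\int\nu_\tau$ forces $F(df)\leq\kappa$, so $f$ is Lipschitz. Strong $W^{1,2}$ convergence preserves the action on $\pi_1$, and $N$ is aspherical, so $f$ is homotopic to $f_0$. Statements (i) and (ii) follow.

By minimality, $\int W_\tau F(df_\tau)\leq\int W_\tau F(df)$. With Fatou's lemma this shows that $W_\tau F(df_\tau)\to WF(df)$ in $L^1$. Hence the right side of (4) converges. We obtain (iii) from Fatou's lemma on the left side, using $\int\nu_\tau\to m$ and $\lambda-\varepsilon\leq\lambda\varphi'(\lambda)\leq\lambda$ on $[0,L]$. This proves the claim.

**Claim 4.** *Let $\eta:[0,\infty)\to[0,1]$ be smooth, nondecreasing and zero near $0$. For small $\varepsilon$,*
$$\int\eta(J)\Big(scal_g+\sum a_{ij}\lambda_i\lambda_j-2v\Big)\leq C'\sqrt\varepsilon.$$

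Where $J>0$, write $df=eP$ with $e$ an isometry and $P$ positive and symmetric. Put $\xi=e^{-1}\mathrm{div}\,e$ and $c_{ijk}=\langle\nabla_ie_j,u_k'\rangle$. The latter is skew in $j,k$. The key point is that
$$Q:=\sum\langle\nabla_ie_j,\nabla_je_i\rangle=\sum c_{ijk}c_{jik}\ \geq\ 0.$$

The terms with $i=j$ are squares, and the other terms with a repeated index vanish. For distinct $i,j,k$ put
$$x=(\lambda_j+\lambda_k)c_{ijk},\qquad y=(\lambda_k+\lambda_i)c_{jki},\qquad z=(\lambda_i+\lambda_j)c_{kij}.$$
Let $b_{ijk}=\langle\nabla df(u_i,u_j),u_k'\rangle$. Differentiating $df=eP$ gives $x=b_{ijk}-b_{ikj}$, and similarly for $y$ and $z$. Since $b_{ijk}=b_{jik}$, we get $x+y+z=0$. The six terms of $Q$ with indices $\{i,j,k\}$ therefore add up to
$$-2\,\frac{\lambda_ix(y+z)+\lambda_jy(z+x)+\lambda_kz(x+y)}{(\lambda_i+\lambda_j)(\lambda_j+\lambda_k)(\lambda_k+\lambda_i)}=\frac{2(\lambda_ix^2+\lambda_jy^2+\lambda_kz^2)}{(\lambda_i+\lambda_j)(\lambda_j+\lambda_k)(\lambda_k+\lambda_i)}\geq0.$$

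Write $\eta$ for $\eta(J)$. In (3) take $U'=\eta e$ and $U=\tilde\eta(J)e$, where $\tilde\eta$ vanishes near 0 and equals 1 near the support of $\eta$. Since $\sum_i\langle\nabla_ie_j,e_i\rangle=-\xi_j$, we obtain
$$\int\eta\Big(Q+scal_g+\sum a_{ij}\lambda_i\lambda_j\Big)=\int\big(\eta|\xi|^2+2\langle\xi,\nabla\eta\rangle\big).\tag{5}$$

On the support of $\tilde\eta(J)$ we have $\lambda_n\geq J/L^{n-1}>2\varepsilon$, so $S=e-\varepsilon eP^{-1}$ there. The Piola identity $\mathrm{div}(JeP^{-1})=0$ and (ii) give
$$\xi=-\nabla w+\varepsilon P^{-1}(\nabla w-\nabla\log J).$$
Substitute this into (5). The term $-2\varepsilon\langle P^{-1}\nabla\log J,\nabla\eta\rangle$ is nonpositive. We also have $\|\nabla w\|_{L^2}\leq C$ and $\|\nabla J\|_{L^2}\leq C'\varepsilon^{-1/2}$. So the right side of (5) is at most
$$2\int\big(\eta|\nabla w|^2-\langle\nabla w,\nabla\eta\rangle\big)+C'\sqrt\varepsilon\ \leq\ 2\int\eta v+C'\sqrt\varepsilon,$$
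by (ii). This proves the claim.

We can now prove (a). Note that $0\le v\leq\delta$ and $\int v\leq m$. By (2) and Claim 4,
$$\int\eta(J)\big(n(n-1)(J^{2/n}-1)-2v\big)\leq C'\sqrt\varepsilon.$$
First let $\eta$ rise from 0 to 1 on $[1+\delta,1+2\delta]$. On its support the bracket is at least $\delta$. So the measure of $\{J\geq1+2\delta\}$ tends to 0 with $\varepsilon$, while $J\leq L^n$ everywhere.

Next let $\eta$ rise from 0 to 1 on $[1,1+\delta^2]$. For $1\le J\leq1+2\delta$ we have $n(J^{2/n}-1)\geq2(J-1)-C\delta^2$. Choosing $\varepsilon=\varepsilon(\kappa)$ small enough, we get
$$(n-1)\int(J-1)_+\leq m+C\delta^2.\tag{6}$$
Since $f$ is onto, $vol(N)\leq\int J$. Letting $\kappa\to\infty$ proves (a).

For the rest of the proof assume the hypotheses of (b). By (a), applied in both directions, the volumes are equal. There is also $a_0>0$ with $a_{ij}\geq a_0$ for $i\ne j$. Let $\kappa\to\infty$ along a sequence, with $\varepsilon(\kappa)$ sufficiently small. Then
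$$\int(1-J)_+\leq\int(J-1)_+\to0.\tag{7}$$
Apply Claim 4 with a fixed $\eta$ equal to 1 on $[\frac12,\infty)$. It shows that the difference of the two sides of (2) tends to 0 in measure. Hence $\lambda_i\lambda_j\to1$ in measure for all $i\neq j$, and so $\lambda_i\to1$ in measure for all $i$. We must still control what happens on sets of small measure.

**Claim 5.** *There is a constant $T_0>1$ such that $\int_{\{\lambda_1>T_0\}}\lambda_1^2\lambda_2\to0$.*

By (i), $\bar W-1\leq C/(\kappa\delta)$ and $\|\sigma\|_{L^n}\leq CL^{1-1/n}$. Hölder's inequality then gives $\int(W-1)\sigma\to0$. By (6), (7) and $\kappa\delta^2\to0$,
$$\kappa m\geq(n-1)L\int(1-J)_+-o(1).$$
Since $\sigma\leq L$, (iii) becomes
$$\int\Big(\sum a_{ij}\lambda_i^2\lambda_j-(n-1)\sigma\min\{J,1\}\Big)\leq o(1).$$
We have $\sigma\min\{J,1\}\leq n\lambda_1J^{1/(n-1)}\leq n\lambda_1^{n/(n-1)}\lambda_2$. So for large $T_0$ the integrand is at least $\frac12a_0\lambda_1^2\lambda_2$ on $\{\lambda_1>T_0\}$. On the complement it is bounded and tends to 0 in measure. This proves the claim.

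Orient $M$ and $N$ so that $\deg f=1$. Since $\int\det df=vol(M)$, (7) gives $\det df\to1$ in $L^1$. Redefine $e$ on the small set $\{\det df\leq0\}$ so that it is everywhere an orientation-preserving isometry.

Lift all the maps to the universal covers, equivariantly for one fixed isomorphism of fundamental groups. For a compactly supported smooth form $\alpha$ on $\tilde N$, put $\alpha^\sharp=e^*(\alpha\circ f)$. This is a uniformly bounded sequence of forms on $\tilde M$.

**Claim 6.** *If $\alpha$ has degree $n-1$, and $\phi$ is a compactly supported Lipschitz function on $\tilde M$, then*
$$\int_{\tilde M}\big(\phi\,(d\alpha)^\sharp+d\phi\wedge\alpha^\sharp\big)\to0.$$

Call a uniformly bounded sequence of pairs of forms $(\beta,\gamma)$ *$q$-good* if there are forms $\beta'$ with $\beta'-\beta\to0$ and $d\beta'-\gamma\to0$ in $L^q_{loc}$.

A 1-good sequence is $q$-good for every $q<\infty$. To see this, replace $(\beta,\gamma)$ by $(\chi\beta,\chi\gamma+d\chi\wedge\beta)$ for a cutoff $\chi$, and regard the forms as living on a sphere. Let $\mathcal G$ be its Green operator and put
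$$\beta''=\beta-d^*\mathcal Gd\beta+d^*\mathcal G\gamma.$$
Then
$$\beta''-\beta=d^*\mathcal G(\gamma-d\beta')+d^*\mathcal Gd(\beta'-\beta),\qquad d\beta''-\gamma=(dd^*\mathcal G-1)(\gamma-d\beta').$$
The operators here have order at most 0, so they are of weak type $(1,1)$. Hence both differences tend to 0 in measure. By the definition of $\beta''$, they are also bounded in $L^{2q}$. So they tend to 0 in $L^q$.

It follows from the Leibniz rule that wedge products of good pairs are good.

Taking $\beta'=f^*\alpha$, Claim 5 shows that $(\alpha^\sharp,(d\alpha)^\sharp)$ is good for every 2-form and every closed 3-form. When $n=4$ it is good for every 3-form, because $\det df\to1$ in $L^1$.

When $n\geq5$, an $(n-1)$-form is a finite sum of terms $y_0\,dy_1\wedge\dots\wedge dy_{n-1}$, with compactly supported functions $y_i$. Each term is the product of the 2-form $y_0\,dy_1\wedge dy_2$ with closed forms of degrees 2 and 3. So the pair is good in all cases. This proves the claim.

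Since $\int\sigma\leq C$, the Poincaré inequality shows that, on a fixed large ball in $\tilde M$, the map $f$ is at bounded mean distance from some point of $\tilde N$. By equivariance, a fixed finite set of generators of $\pi_1N$ moves that point a bounded amount. So the point stays in a bounded set, and $\int_Md(f,f_0)\leq C$, where distance is measured between the lifts.

The measures $(id,f)_*dvol$ on $(\tilde M\times\tilde N)/\pi_1$ are therefore tight. Let $\mu$ be a limit. Its marginal on $N$ is $dvol_h$, because $f$ has degree one and $\det df\to1$ in $L^1$. So $\mu$ disintegrates into an equivariant family of probability measures $\mu_y$ on $\tilde M$, for $y\in\tilde N$. They have finite first moments, because the lift of $f_0$ is a quasi-isometry.

For 1-Lipschitz $\phi$, Claim 6 gives
$$\Big|\int_{\tilde N}\Big(\int\phi\,d\mu_y\Big)\,d\alpha\Big|\leq\int_{\tilde N}|\alpha|.$$
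Thus $y\mapsto\int\phi\,d\mu_y$ is 1-Lipschitz off a null set. By Kantorovich duality, $y\mapsto\mu_y$ has a representative that is 1-Lipschitz for the $L^1$ Wasserstein distance.

The barycenter map of the CAT(0) space $\tilde M$ is 1-Lipschitz for that distance [St, Theorem 6.3]. So the barycenters of the $\mu_y$ define a 1-Lipschitz map $N\to M$ that is a homotopy inverse of $f_0$. A 1-Lipschitz map of degree one between closed manifolds of equal volume is an isometry [BCG, Appendix C]. This proves the Proposition.

We now return to the Ricci flow. On the manifolds of Theorem 1, negative curvature is always lost.

**Corollary 1.** *Let $\hat M$ be a finite cover of the manifold of Theorem 1. The Ricci flow starting at any negatively curved metric on $\hat M$ ceases to be negatively curved at some finite time at which it is still smooth. In particular, the Kähler–Ricci flow on closed surfaces does not preserve negative sectional curvature.*

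**Proof.** Suppose the solution of $\partial_tg=-2Ric$ is negatively curved for as long as it exists. The maximum principle gives $scal\geq-2/t$. So the curvature is $O(1/t)$ and the flow exists for all time. The same inequality shows that $t^{-2}vol(g(t))$ is nonincreasing.

For closed manifolds of dimension at least 4 with curvatures in $[-1,0)$, the volume is bounded below, and the diameter is bounded in terms of the volume [Gr]. By Cheeger's injectivity radius estimate and Hamilton's compactness theorem, the flows $s^{-1}g(st)$ subconverge as $s\to\infty$ to a nonpositively curved flow on $\hat M$.

For the limit, $t^{-2}vol$ is constant, so $scal=-2/t$. The equation $\partial_t\,scal=\Delta\,scal+2|Ric|^2$ then shows that the limit is Einstein, contradicting Theorem 1. This proves the corollary.

In the terminology of [FO], a flow *converges smoothly* if it converges to a negatively curved Einstein metric. An *Einstein correspondence* assigns such a metric to every sufficiently pinched one. Theorem 2 immediately gives the following.

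**Corollary 2.** *For $n\geq5$ there is no Einstein correspondence, even if one may pass to finite covers and then to homotopy equivalent manifolds. On a closed manifold homotopy equivalent to a finite cover of an example from Theorem 2, no Ricci flow converges smoothly.*

**Remark.** Two questions are not settled here. The curvature of the four-dimensional examples is not close to $-1$, and the proof of Theorem 2 has no direct analogue for $n=4$, because smooth finite group actions on $S^3$ are linear. Also, nothing above excludes Einstein metrics with some positive sectional curvature. The manifolds of Theorem 1 have one.
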